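\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exm}[thm]{Example}
\theoremstyle{remark}
\newtheorem{remk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\A}{{\mathbb A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\G}{{\mathbb G}}
\newcommand{\Laz}{{\mathbb L}}
\newcommand{\N}{{\mathbb N}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\sC}{{\mathcal C}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sF}{{\mathcal F}}
\newcommand{\sG}{{\mathcal G}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sK}{{\mathcal K}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sV}{{\mathcal V}}
\newcommand{\CH}{\operatorname{CH}}
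\newcommand{\bCH}{\operatorname{bCH}}
\newcommand{\bPic}{\operatorname{bPic}}
\newcommand{\bK}{\mathrm{b}K}
\newcommand{\bOm}{\mathrm{b}\Omega}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Toric moving lemma]{A toric moving lemma and the presentation of birational Chow rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine by generators and relations the direct limit of the Chow rings of all smooth birational models of a variety in characteristic zero. With integer coefficients, this ring is the symmetric algebra on line bundles modulo one family of relations: the product of two disjoint effective divisors is zero. We prove the corresponding statement for algebraic cobordism, and also for the Grothendieck ring, where no base field is needed.

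The main step is a moving lemma, which says that after a blow-up every cycle class, and every relation among cycle classes, comes from a smooth toric scheme. As an application, we present the Chow group of zero-cycles of a smooth projective variety in terms of the finite-dimensional subspaces of its function field.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The most concrete way to know a ring is to have generators and relations for it, and in intersection theory this is seldom possible. The classical exception is the theorem of Jurkiewicz and Danilov \cite{Da}. The Chow ring of a smooth complete toric variety is generated by the boundary divisors, and there are two kinds of relations: principal divisors vanish, and so does a product of divisors with no common point. For a general smooth variety nothing of this sort is true. Divisors do not generate the Chow ring, and the relations they satisfy can come from rational functions on arbitrary subvarieties. We show in this paper that both defects disappear, for every variety in characteristic zero, once blow-ups are allowed.

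The object to consider is the birational Chow ring, or b-Chow ring,
\[
\bCH^*(X)=\varinjlim_{Y\to X}\CH^*(Y),
\]
where $Y$ runs over the smooth varieties which are projective and birational over $X$. It contains $\CH^*(X)$ as a direct summand if $X$ is smooth. Limits of this kind extend Shokurov's b-divisors to higher codimension. They were studied by Aluffi \cite{Al}, and they have since been used for the double ramification cycle \cite{HPS} and, modulo numerical equivalence, for dynamical degrees \cite{DF}. If $X$ is toric and only toric blow-ups are taken, the limit is well understood. With rational coefficients it is McMullen's polytope algebra, by Fulton--Sturmfels \cite{FS} and Brion \cite{Br}, and there is a parallel description of the Grothendieck ring due to Morelli \cite{Mo}.

For general $X$, Molcho, Pandharipande and Schmitt \cite{MPS} proved that the rational b-Chow ring is generated by divisors. This leaves the problem of finding the relations. Our solution is that there are only the obvious ones:
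\begin{equation}\label{eqn:main}
\bCH^*(X)\ \cong\ \frac{\Sym^*_{\Z}\bPic(X)}{\big(D\cdot D'\ :\ D,\,D'\text{ effective and disjoint}\big)} .
\end{equation}
In particular, the integral b-Chow ring is a quadratic algebra.

The closest earlier work that we know comes from tropical geometry. Mikami \cite{Mi} identified the rational Chow groups of a smooth variety with tropical cohomology groups over a trivially valued field, using a tropical version of Milnor $K$-theory and spaces of valuations. Amini and Piquerez \cite{AP} identified the Chow ring of a fan with a part of the tropical cohomology of its compactification. It should be possible to extract \eqref{eqn:main} with rational coefficients from these two results, although we have not seen it stated. That route does not see the torsion of Chow groups, which can be very large \cite{Sc}, and it does not reach the integral Grothendieck ring or algebraic cobordism. Our proof uses neither result. It does use the idea, found in these papers and in \cite{Pa}, of approximating a space of valuations by fans and comparing the resulting cochain complexes with a Gersten complex.

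The paper is arranged as follows. In Section~\ref{sec:def} we introduce the birational rings and their candidate presentations. Section~\ref{sec:K} treats the Grothendieck ring, where a direct argument is available. We prove in Theorem~\ref{thm:K} the analogue of \eqref{eqn:main} for every integral Noetherian scheme with an ample line bundle. The point is to move a line bundle off a divisor on which it is trivial. We do this by an induction on the part that cannot yet be moved, as in Chow's moving lemma \cite{Ch}.

Sections~\ref{sec:prelim}, \ref{sec:toric} and \ref{sec:limit} contain the proof of the toric moving lemma, Theorem~\ref{thm:ML}. A smooth model with a sufficiently large normal crossing divisor maps to a smooth toric scheme having the same strata. We show that in the limit these maps are bijective on Chow groups and surjective on the first higher Chow groups. The difficulty is that a blow-up which turns one subvariety into a stratum creates new cycles and new relations, so that one cannot treat them one at a time. We avoid this by expressing Chow groups as sheaf cohomology, which commutes with the limit, and by making the comparison on stalks.

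In Section~\ref{sec:appl} we deduce \eqref{eqn:main} and its analogue for algebraic cobordism (Theorem~\ref{thm:main}). The statement about higher Chow groups is what allows us to pass from one theory to the other. For projective $X$ the result can be written without any geometry. Corollary~\ref{cor:field} presents $\bCH^*(X)$, and hence the Chow group of zero-cycles, by symbols attached to subspaces of the function field, much as one presents Milnor $K$-theory. We also show that rational equivalence on $X$ is detected by the singular cohomology of toric spaces.

The last section shows that the range of the moving lemma is sharp and discusses positive characteristic. There we obtain the Grothendieck ring with integer coefficients, but we do not obtain the integral Chow ring.

In Sections~\ref{sec:prelim}--\ref{sec:appl}, $k$ is a field of characteristic zero. A variety is an integral quasi-projective $k$-scheme. Smooth $k$-schemes are of finite type, but they are not required to be separated.

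\section{Birational Chow rings}\label{sec:def}

In this section we define the rings to be compared, and the maps between them.

\subsection{Models}
Let $X$ be an integral Noetherian scheme with an ample line bundle, and let $K$ be its function field. A \emph{model} of $X$ is an integral scheme $Y$ with a projective birational morphism to $X$. Every model has an ample line bundle. There is at most one $X$-morphism between two models, and any two models are dominated by a third. We set
\[
\bPic(X)=\varinjlim_Y\operatorname{Pic}(Y),\qquad \bK_0(X)=\varinjlim_Y K_0(Y),
\]
where $K_0$ is the Grothendieck ring of vector bundles. A divisor or a bundle and its pull-backs to higher models are denoted by the same letter.

If $X$ is a variety over a field of characteristic zero, the smooth models are cofinal \cite{Hi}. We then define $\bCH^*(X)$ and $\bOm^*(X)$ as the direct limits of $\CH^*(Y)$ and $\Omega^*(Y)$ over the smooth models. Here $\Omega^*$ is the algebraic cobordism of Levine and Morel \cite{LM}. If $X$ is itself smooth, the push-forward maps $\CH^*(Y)\to\CH^*(X)$ define an additive retraction of $\CH^*(X)\to\bCH^*(X)$, by the projection formula.

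\begin{defn}
A \emph{disjoint pair} is a pair of elements of $\bPic(X)$ of the form $(\sO(D),\sO(D'))$, where $D$ and $D'$ are effective Cartier divisors with disjoint supports on some model.
\end{defn}

The following standard fact produces many such pairs.

\begin{lem}\label{lem:inf}
Let $E$ and $G$ be effective Cartier divisors on a model. On every sufficiently high model, the ideal $\sI_E+\sI_G$ defines an effective Cartier divisor $E\wedge G$, and the divisors $E-E\wedge G$ and $G-E\wedge G$ are effective and disjoint.
\end{lem}
\begin{proof}
The ideal is invertible on any model dominating its blow-up. If $(a,b)=(c)\ne0$ in a local domain, then $a/c$ and $b/c$ generate the unit ideal.
\end{proof}

\subsection{The presentations}
Let $\Laz$ be the Lazard ring and $F$ the universal formal group law.

\begin{defn}\label{defn:rings}
We define three commutative rings. In each case $(L,L')$ runs over the disjoint pairs.
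\begin{enumerate}
\item $A^*(X)$ is the quotient of $\Sym^*_{\Z}\bPic(X)$ by the products $x_Lx_{L'}$. Here $x_L$ denotes $L$ viewed as an element of degree one.
\item $R(X)$ is the quotient of the group ring $\Z[\bPic(X)]$ by the elements $(1-[L])(1-[L'])$.
\item If $X$ is a variety of dimension $n$, then $A^*_\Omega(X)$ is the graded $\Laz$-algebra with generators $x_M$ of degree one, for $M\in\bPic(X)$, and relations
\[
x_M^{n+1}=0,\qquad x_{\sO}=0,\qquad x_{M\otimes M'}=F(x_M,x_{M'}),\qquad x_Lx_{L'}=0 .
\]
\end{enumerate}
\end{defn}

If $D$ and $D'$ are disjoint, the Koszul complex
\[
0\to\sO\to\sO(D)\oplus\sO(D')\to\sO(D+D')\to0
\]
is exact. Hence $[L]\mapsto[L]$ defines a ring homomorphism $R(X)\to\bK_0(X)$. On a smooth model, the class $c_1(\sO(D))$ is supported on $D$, where $\sO(D')$ is trivial. Hence for a variety in characteristic zero, $x_L\mapsto c_1(L)$ defines graded ring homomorphisms
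\begin{equation}\label{eqn:theta}
A^*(X)\to\bCH^*(X),\qquad A^*_\Omega(X)\to\bOm^*(X).
\end{equation}

\section{Presentation of the Grothendieck ring}\label{sec:K}

Our aim in this section is the following result. Its proof is independent of the rest of the paper.

\begin{thm}\label{thm:K}
Let $X$ be an integral Noetherian scheme with an ample line bundle. Then the map $R(X)\to\bK_0(X)$ is an isomorphism.
\end{thm}

We first show that the relations of $R(X)$ imply an apparently larger family of relations.

\begin{prop}[Moving lemma for line bundles]\label{prop:line}
Let $Y$ be a model, let $M$ be a line bundle on $Y$, and let $Z\subset Y$ be a closed subscheme such that $M|_Z$ is trivial. Let $\pi:Y'\to Y$ be a higher model, and let $E$ be an effective Cartier divisor on $Y'$ which is a closed subscheme of $\pi^{-1}(Z)$. Then
\[
(1-[M])(1-[\sO(E)])=0\quad\text{in }R(X).
\]
\end{prop}
\begin{proof}
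We fix $Y$, $M$ and $Z$, and use Noetherian induction on the closed subset $B=\pi(E)$ of $Y$. This subset does not change if $Y'$ is replaced by a higher model. If $B$ is empty, then $E=0$ and we are done.

Otherwise, choose a point $b\in B$. There are an ample line bundle $H$ on $Y$ and a section $t$ of $H$ whose non-vanishing locus $Y_t$ is an affine neighborhood of $b$. Let $e$ be a trivializing section of $M|_Z$, and lift its restriction to $Z\cap Y_t$ to a section $\tilde e$ of $M$ over $Y_t$. For $N$ large, $t^N\tilde e$ extends to a global section $s'$ of $M\otimes H^N$. After increasing $N$, we may assume that
\begin{equation}\label{eqn:ss}
s'|_Z=s|_Z\cdot e,\qquad\text{where } s=t^N.
\end{equation}
Neither $s$ nor $s'$ vanishes at $b$. Let $G$ and $G'$ be their divisors of zeros.

By Lemma~\ref{lem:inf}, we may assume that $E\wedge G$ and $G\wedge G'$ are defined on $Y'$. Put
\[
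E_2=E\wedge G,\quad E_1=E-E_2,\quad G_0=G-G\wedge G',\quad G_0'=G'-G\wedge G'.
\]
Then $M\cong\sO(G_0'-G_0)$ on $Y'$.

\medskip
\noindent{\bf Claim:} \emph{$E_1$ is disjoint from $G_0$ and from $G_0'$.}

Let $y$ be a point of $E_1$. Near $\pi(y)$, trivialize $H$ arbitrarily and trivialize $M$ by a lift of $e$. Then $s$ and $s'$ become elements of the local ring $(\sO_{Y',y},\mathfrak m)$. Let $\epsilon$ be a local equation of $E$. Since $E\subset\pi^{-1}(Z)$, we get $s'-s\in(\epsilon)$ from \eqref{eqn:ss}. By Lemma~\ref{lem:inf}, the point $y$ does not lie on $G-E_2$. Thus $s$ is a local equation of $E_2$, and $\epsilon\in s\mathfrak m$. It follows that $s'\in s(1+\mathfrak m)$. So $G=G'$ near $y$, which proves the Claim.
\medskip

Let $z=1-[\sO(E_1)]$. By the Claim, $[\sO(G_0)]z=z=[\sO(G_0')]z$ in $R(X)$, and therefore $(1-[M])z=0$. On the other hand, $E_2$ is a closed subscheme of $E$, and its image in $Y$ is a closed subset of $B$ which misses $b$. So $(1-[M])(1-[\sO(E_2)])=0$ by induction. The proposition follows, because
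\[
1-[\sO(E)]=z+[\sO(E_1)]\,(1-[\sO(E_2)]).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:K}]
We construct the inverse. Let $\sV$ be a vector bundle of rank $r$ on a model, and let $V_\bullet$ be a full flag of $K$-subspaces of its generic fiber. This flag is a rational section of the flag bundle of $\sV$, and the closure of the section is a model. On it, $V_\bullet$ extends uniquely to a flag of subbundles $\sV_\bullet$. We put
\[
\psi(\sV,V_\bullet)=\sum_{i=1}^r[\sV_i/\sV_{i-1}]\in R(X).
\]
This does not change when we pass to a higher model.

\medskip
\noindent{\bf Claim:} \emph{$\psi(\sV,V_\bullet)$ does not depend on $V_\bullet$.}

Any two full flags are joined by a chain of flags in which consecutive members differ in one subspace only. Passing to the corresponding subquotient, we may assume that $r=2$ and that the flags are given by distinct line subbundles $L,L'\subset\sV$. The wedge product $L\otimes L'\to\det\sV$ is non-zero. Let $Z$ be its divisor of zeros. Then $\sV/L\cong L'(Z)$ and $\sV/L'\cong L(Z)$. The two values of $\psi$ therefore differ by
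\[
[L]\,(1-[M])(1-[\sO(Z)]),\qquad M=L'\otimes L^{-1}.
\]
The map $L'\to\sV/L$ vanishes on $Z$. So the subbundles $L|_Z$ and $L'|_Z$ of $\sV|_Z$ coincide, and $M|_Z$ is trivial. The Claim now follows from Proposition~\ref{prop:line} with $E=Z$.
\medskip

Given a short exact sequence of vector bundles, we can compute $\psi$ of the middle term from a flag passing through the first term. Thus $\psi$ is additive, and it defines a homomorphism of groups $\bK_0(X)\to R(X)$. It sends the class of a line bundle $L$ to $[L]$. Both groups are spanned by line bundles, so $\psi$ is inverse to the map of the theorem.
\end{proof}

\section{Preliminaries for the toric moving lemma}\label{sec:prelim}

We now fix a variety $X$ of dimension $n$ over $k$, with function field $K$. We write $\sK_p$ for the Zariski sheaf of Milnor $K$-groups. Below we define a directed set of \emph{frames} $\alpha$. Each frame gives a smooth model $Y_\alpha$, a smooth toric scheme $T_\alpha$ and a morphism $\phi_\alpha:Y_\alpha\to T_\alpha$. This section and the next two prove the following.

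\begin{thm}[Toric moving lemma]\label{thm:ML}
For every $p\ge0$, the pull-back map
\[
\phi^*:\varinjlim_\alpha H^q(T_\alpha,\sK_p)\longrightarrow\varinjlim_\alpha H^q(Y_\alpha,\sK_p)
\]
is bijective for $q=p$ and surjective for $q=p-1$.
\end{thm}

\subsection{Milnor $K$-sheaves}
We use three known facts about a smooth $k$-scheme $V$.

\smallskip
\noindent(K1) The stalks of $\sK_p$ are generated by symbols of units, and $\sK_p$ has the flasque Gersten resolution $\sC^\bullet_V$, where
\[
\sC^q_V(U)=\bigoplus_{y\in U^{(q)}}K^M_{p-q}(k(y)).
\]
See \cite{Ke} and \cite{Ro}. In particular, if $V$ is irreducible then $\sK_p$ is a subsheaf of the constant sheaf $K^M_p(k(V))$.

\smallskip
\noindent(K2) If $V=\A^a\times\G_m^b$, then $H^q(V,\sK_*)=0$ for $q>0$. The ring $H^0(V,\sK_*)$ is the free $K^M_*(k)$-module on the symbols $\{t_{j_1},\dots,t_{j_r}\}$ with $j_1<\dots<j_r$, where the $t_j$ are the coordinates of $\G_m^b$. This follows from homotopy invariance and localization \cite{Ro}.

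\smallskip
\noindent(K3) For $m\ge2p-1$ there is an isomorphism $H^m(V,\Z(p))\cong H^{m-p}(V,\sK_p)$, natural in $V$, where the left side is motivic cohomology. Indeed, the top cohomology sheaf of $\Z(p)$ is $\sK_p$, in degree $p$ \cite{Ke}. The Gersten resolutions \cite[Lecture 24]{MVW} of the lower cohomology sheaves have no terms in degrees $\ge p-1$, because $\Z(0)$ and $\Z(1)$ are concentrated in degrees $0$ and $1$.

\smallskip
By (K1) and (K3), we have $H^m(V,\Z(p))=0$ for $m>2p$. We write $\CH^p(V)$ for $H^{2p}(V,\Z(p))$. For quasi-projective $V$, this gives the usual Chow ring.

\subsection{Frames}
Let $Y$ be a smooth model, and let $D$ be a simple normal crossing divisor on $Y$ with irreducible components $D_i$, $i\in I$. For $\sigma\subset I$ put $D_\sigma=\bigcap_{i\in\sigma}D_i$, with $D_\emptyset=Y$. The sets $\sigma$ with $D_\sigma\neq\emptyset$ form a simplicial complex $\Delta$, and they have at most $n$ elements.

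Let $S\subset K^\times$ be a finite set of units on $Y\setminus D$. We write $M=\Z^S$. For $m\in M$, we put
\[
f^m=\prod_{s\in S}s^{m_s}\in K^\times,\qquad \ord_i(m)=\ord_{D_i}(f^m).
\]

\begin{defn}\label{defn:frame}
The triple $\alpha=(Y,D,S)$ is a \emph{frame} if the following conditions hold.
\begin{enumerate}
\item $D_\sigma$ is irreducible for every $\sigma\in\Delta$.
\item A subset of $I$ lies in $\Delta$ as soon as all its two-element subsets do.
\item If $y\in D_i$, then some $f^m$ is a local equation of $D_i$ at $y$. Equivalently, the map $(\ord_i)_{i\in\sigma}:M\to\Z^\sigma$ is surjective for every $\sigma\in\Delta$.
\end{enumerate}
We write $\beta\ge\alpha$ if $Y_\beta$ dominates $Y_\alpha$, the inverse image of the divisor of $\alpha$ is contained in the divisor of $\beta$, and $S_\alpha\subset S_\beta$.
\end{defn}

The device of adding general ample divisors in the next proof is familiar from tropical compactifications ({\sl cf.} \cite{LQ}).

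\begin{lem}\label{lem:exist}
Let $Y_0$ be a model, let $Z_1,\dots,Z_r$ be proper closed subsets of $Y_0$, and let $S_0\subset K^\times$ be finite. Then there is a frame $(Y,D,S)$ such that $Y$ dominates $Y_0$, the inverse image of each $Z_j$ is a union of components of $D$, and $S_0\subset S$. In particular, the frames form a directed set, and the $Y_\alpha$ are cofinal among the models.
\end{lem}
\begin{proof}
We blow up the $Z_j$ and apply resolution of singularities. This gives a smooth model $Y_1$ and a simple normal crossing divisor $D^1$ such that the inverse image of each $Z_j$ is a union of components of $D^1$, and the elements of $S_0$ are units outside $D^1$.

Choose very ample line bundles $H_1,\dots,H_l$ on $Y_1$ such that the class of each component of $D^1$ is of the form $H_a-H_b$. By Bertini's theorem, we can add to $D^1$ a collection of $n+1$ general members of each $|H_a|$ and obtain a simple normal crossing divisor $D^2$. At most $n$ of the added divisors pass through a given point $y$. So for each $a$, one of the added members $G_a$ of $|H_a|$ misses $y$.

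Let $C$ be a component of $D^2$ through $y$. If $C$ is a component of $D^1$, of class $H_a-H_b$, take a function with divisor $C-G_a+G_b$. If $C$ is a component of an added member $G$ of $|H_a|$, take a function with divisor $G-G_a$. In both cases the function is a unit outside $D^2$ and a local equation of $C$ at $y$. Finitely many such functions suffice for all $y$ and $C$. Adding them to $S_0$, we get a set $S$ for which $(Y_1,D^2,S)$ satisfies (3).

Finally, we take the barycentric subdivision. That is, we blow up the closed strata of $D^2$, or rather their proper transforms, in order of increasing dimension. Here a closed stratum is a connected component of an intersection of components of $D^2$. Let $Y$ be the result and $D$ the reduced inverse image of $D^2$. The components of $D$ correspond to the closed strata of $D^2$. A set of components has a common point exactly when the corresponding strata form a chain, and the intersection is then irreducible. This gives (1) and (2). In each blow-up, the components through a point have local equations which are Laurent monomials in the local equations downstairs. Hence (3) is preserved.
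\end{proof}

\subsection{The toric scheme of a frame}
Fix a frame $\alpha=(Y,D,S)$. For $\sigma\in\Delta$, put
\[
P_\sigma=\{m\in M: \ord_i(m)\ge0\ \ \forall i\in\sigma\},\quad
M_\sigma=\{m\in M: \ord_i(m)=0\ \ \forall i\in\sigma\}.
\]
Condition (3) gives $P_\sigma\cong\N^\sigma\times M_\sigma$. Thus
\[
T_\sigma=\Spec k[P_\sigma]\cong\A^\sigma\times\Spec k[M_\sigma].
\]
We write $t^m$ for the monomial attached to $m$. For $\tau\subset\sigma$, the scheme $T_\tau$ is the open subset of $T_\sigma$ on which the coordinates indexed by $\sigma\setminus\tau$ do not vanish. We glue the $T_\sigma$, identifying $T_\sigma$ and $T_{\sigma'}$ along $T_{\sigma\cap\sigma'}$, and obtain a smooth irreducible $k$-scheme $T=T_\alpha$. It need not be separated, since different components of $D$ may define the same linear form on $M$. The coordinate hyperplanes glue to a simple normal crossing divisor on $T$, with components $B_i$ for $i\in I$. Its complex is again $\Delta$.

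We give $\Delta$ the topology in which a subset is open if it contains all subsets of each of its members. Let $V$ be $Y$ or $T$. Sending a point to the set of boundary components through it defines a continuous surjection
\[
\rho_V:V\to\Delta .
\]
The fiber $V^\circ_\sigma=\rho_V^{-1}(\sigma)$ is a smooth irreducible stratum of codimension $|\sigma|$. The smallest open neighborhood of $\sigma$ has inverse image $V_\sigma=\bigcup_{\tau\subset\sigma}V^\circ_\tau$. For $V=T$ this agrees with the notation above, and $T^\circ_\sigma=\Spec k[M_\sigma]$.

If $m\in P_\sigma$, then $f^m$ is regular on $Y_\sigma$. The maps $t^m\mapsto f^m$ therefore glue to a morphism
\[
\phi=\phi_\alpha:Y\to T .
\]
By (3), we have $\phi^*B_i=D_i$ as Cartier divisors, and so $\rho_T\circ\phi=\rho_Y$.

These constructions are functorial. Let $\beta\ge\alpha$, and let $\pi:Y_\beta\to Y_\alpha$ be the natural map. Each $\pi^{-1}(D_i)$ is a union of boundary components of $Y_\beta$. So $\pi$ maps each stratum into a stratum, and it induces a continuous map $\Delta_\beta\to\Delta_\alpha$, which we write $\sigma\mapsto\bar\sigma$. Since regular functions pull back to regular functions, the inclusion $M_\alpha\subset M_\beta$ maps $P_{\bar\sigma}$ into $P_\sigma$. We get a morphism $T_\beta\to T_\alpha$ compatible with the maps $\phi$ and $\rho$.

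\section{Cycles on toric schemes}\label{sec:toric}

In this section we fix a frame and compute the cohomology of $T$. For separated toric varieties, computations of this kind are well known; see \cite{Da} for Chow rings and \cite{KU} for cobordism.

\subsection{The complex of strata}
Fix $p\ge0$, and let $V$ be $Y$ or $T$. We define sheaves on $\Delta$ by
\[
\sG^q_V(U)=\bigoplus_{\sigma\in U,\ |\sigma|=q}H^0(V^\circ_\sigma,\sK_{p-q}).
\]
They are flasque, and they vanish for $q>\min(p,n)$. Restriction to the generic points of the strata makes $\sG^q_V$ a subsheaf of $\rho_{V*}\sC^q_V$.

\begin{lem}\label{lem:strata}
The sheaves $\sG^q_V$ form a subcomplex of $\rho_{V*}\sC^\bullet_V$, and the kernel of $\sG^0_V\to\sG^1_V$ is $\rho_{V*}\sK_p$. Pull-back along the maps $Y^\circ_\sigma\to T^\circ_\sigma$ defines a morphism of complexes $\phi^*:\sG^\bullet_T\to\sG^\bullet_Y$.
\end{lem}
\begin{proof}
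Let $a\in H^0(V^\circ_\sigma,\sK_{p-q})$. It has no residues at points of $V^\circ_\sigma$. So its Gersten differential is a sum of elements $a_\tau$ at the generic points of the strata $V^\circ_\tau$ with $\tau=\sigma\cup\{i\}$. A point of $V^\circ_\tau$ lies in the closure of no other stratum of the same codimension. Hence $d(da)=0$ shows that $a_\tau$ has no residues on $V^\circ_\tau$, and we have a subcomplex. The description of the kernel follows from (K1).

To compare the residues from $\sigma$ to $\tau=\sigma\cup\{i\}$, use (3) to choose $m\in M_\sigma$ with $\ord_i(m)=1$. Then $M_\sigma=\Z m\oplus M_\tau$. By (K2), any element of $H^0(T^\circ_\sigma,\sK_*)$ has the form $a+\{t^m\}b$, where $a$ and $b$ lie in the subring generated by $k^\times$ and the $t^{m'}$ with $m'\in M_\tau$. Its residue is the restriction of $b$ to $T^\circ_\tau$. On $D_\sigma$, the function $f^m$ is a uniformizer along $D_\tau$, and the $f^{m'}$ are units along $D_\tau$. So the residue of the pull-back is the pull-back of the residue.
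\end{proof}

\begin{prop}\label{prop:resol}
The complex $\sG^\bullet_T$ is a resolution of $\rho_{T*}\sK_p$, and the natural maps
\[
H^q(\Delta,\rho_{T*}\sK_p)\to H^q(\sG^\bullet_T(\Delta))\to H^q(T,\sK_p)
\]
are isomorphisms. In particular, $\CH^p(T)=0$ for $p>n$.
\end{prop}
\begin{proof}
Let $\sigma\in\Delta$. Write $T_\sigma=\A^\sigma\times T^\circ_\sigma$, with coordinates $z_i$ on the first factor, and put $N=H^0(T^\circ_\sigma,\sK_*)$. By (K2), the direct sum over $p$ of the stalks of $\sG^\bullet_T$ at $\sigma$ is a free $N$-module. A basis consists of the symbols $\prod_{j\in J}\{z_j\}$ on the strata $T^\circ_\tau$, where $\tau$ and $J$ are disjoint subsets of $\sigma$. As a complex, it is the tensor product of $N$ with the complexes
\[
\Z\cdot1\oplus\Z\cdot\{z_i\}\longrightarrow\Z,\qquad 1\mapsto0,\quad\{z_i\}\mapsto1,
\]
for $i\in\sigma$. So it has no cohomology in positive degrees.

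This proves the first assertion, and shows that the first map is an isomorphism. By (K2), the higher direct images of $\sK_p$ under $\rho_T$ vanish. Hence the composite of the two maps is an isomorphism as well.
\end{proof}

\subsection{Chow ring and cobordism ring}
For a smooth $k$-scheme $V$, we put $\Omega^p(V)=\MGL^{2p,p}(V)$. For quasi-projective $V$, this agrees with the theory of Levine and Morel \cite{Le}.

We need the following facts about the slice tower $f_j\MGL$ in characteristic zero, due to Hopkins--Morel, Hoyois and Spitzweck (see \cite[Section 8]{Ho} and \cite{Sp}). One has $f_0\MGL=\MGL$. The $j$-th slice is $\Sigma^{2j,j}H\Z\otimes\Laz_j$, where $\Laz_j$ is the homogeneous part of $\Laz$ of dimension $j$, a free abelian group of finite rank. Finally, $f_j\MGL$ is $j$-connective for the homotopy $t$-structure.

Fix $p\in\Z$, and let $\Phi_j(V)$ be the spectrum of maps from $\Sigma^\infty V_+$ to $\Sigma^{2p,p}f_j\MGL$. Then $\pi_0\Phi_0(V)=\Omega^p(V)$, and
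\begin{equation}\label{eqn:layers}
\pi_i\big(\Phi_j(V)/\Phi_{j+1}(V)\big)=H^{2(p+j)-i}(V,\Z(p+j))\otimes\Laz_j .
\end{equation}
Moreover, $\pi_i\Phi_j(V)=0$ for $i<p+j-\dim V$. Descending induction on $j$ now gives two consequences.

\smallskip
\noindent(S1) $\pi_i\Phi_j(V)=0$ for all $i<0$ and $j\geq0$.

\smallskip
\noindent(S2) If $\CH^r(V)=0$ for all $r>n$, then $\pi_0\Phi_j(V)=0$ whenever $p+j>n$.

\begin{prop}\label{prop:SR}
Let $x_i=c_1(\sO(B_i))$. Then $\CH^*(T)$ is generated by the $x_i$, with the relations
\[
x_ix_j=0\quad(\{i,j\}\notin\Delta),\qquad \sum_i\ord_{D_i}(s)\,x_i=0\quad(s\in S).
\]
For every sufficiently large $N$, the $\Laz$-algebra $\Omega^*(T)$ is generated by the $x_i$, with the relations $x_i^{N+1}=0$ and the same two families, where sums and integer multiples are now formed with the group law $F$.
\end{prop}
\begin{proof}
Let $h^*$ be $\CH^*$ or $\Omega^*$. For a smooth closed subscheme $Z$ of codimension $c$ in a smooth scheme $V$, the Gysin sequence
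\[
h^{*-c}(Z)\to h^*(V)\to h^*(V\setminus Z)\to0
\]
is exact. The surjectivity on the right comes from (K3) or (S1). If the restriction $h^*(V)\to h^*(Z)$ is surjective, the projection formula gives
\begin{equation}\label{eqn:loc}
h^*(V\setminus Z)=h^*(V)/([Z]).
\end{equation}

Let $W\subset\A^I$ be the open set of points $w$ such that $\{i:w_i=0\}\in\Delta$. By Definition~\ref{defn:frame}(2), it is the complement of the subspaces $w_i=w_j=0$ with $\{i,j\}\notin\Delta$. The torus $G=\G_m^I$ acts on $W\times\G_m^S$, in the standard way on $W$ and by the character $\prod_ig_i^{-\ord_{D_i}(s)}$ on the coordinate $u_s$ of $\G_m^S$. The formula
\[
t^m=u^m\prod_iw_i^{\ord_i(m)}
\]
defines a morphism $W\times\G_m^S\to T$, and this is a $G$-torsor. Indeed, over $T_\sigma$ the invariant functions form the ring $k[P_\sigma]$, and by Definition~\ref{defn:frame}(3) every character of $G$ is the weight of an invertible monomial. The line bundle attached to the $i$-th character is $\sO(B_i)$.

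Consider the smooth quasi-projective toric variety
\[
T'=\big(W\times\G_m^S\times(\A^{N+1}\setminus0)^I\big)/G .
\]
We compute $h^*(T')$ in two ways. First, $T'$ is obtained from $T$ by passing successively to the complement of the zero section in the bundles $\sO(B_i)^{\oplus(N+1)}$. By homotopy invariance and \eqref{eqn:loc}, we get $h^*(T')=h^*(T)/(x_i^{N+1})$. Each $x_i$ is nilpotent, since it vanishes on the members of a finite open cover of $T$. So $h^*(T')=h^*(T)$ for large $N$.

Second, $T'$ is fibered over $(\P^N)^I$, and $x_i$ is the pull-back of the $i$-th hyperplane class. We obtain $T'$ from the total space of $\bigoplus_i\sO_i(1)$ by removing the subbundles $w_i=w_j=0$ for $\{i,j\}\notin\Delta$, and then passing to the complement of the zero section in $\bigotimes_i\sO_i(-\ord_{D_i}(s))$ for each $s\in S$. All schemes occurring in this process are open in vector bundles over $(\P^N)^I$. Their rings are therefore quotients of $h^*((\P^N)^I)$, and \eqref{eqn:loc} applies at each step. This yields the stated relations, together with $x_i^{N+1}=0$. For Chow rings the latter can be dropped, since in any given degree we may take $N$ larger than that degree.
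\end{proof}

\section{Limits of stratifications and the moving lemma}\label{sec:limit}

For a single frame, the finite space $\Delta$ retains very little of $Y$. We now show that nothing is lost in the limit.

\subsection{Passage to the limit}

\begin{lem}\label{lem:homeo}
The maps $\rho_{Y_\alpha}$ induce a homeomorphism $\varprojlim_\alpha Y_\alpha\to\varprojlim_\alpha\Delta_\alpha$.
\end{lem}
\begin{proof}
The fiber over a point of the target is an inverse limit of strata. These are non-empty, and they are compact Hausdorff in the constructible topology. So the map is surjective.

Let $U\subset Y_\alpha$ be a non-empty open set. By Lemma~\ref{lem:exist}, there is a frame $\beta\ge\alpha$ such that the inverse image of $Y_\alpha\setminus U$ is a union of boundary components. The inverse image of $U$ in $Y_\beta$ then comes from an open subset of $\Delta_\beta$. Thus the topology of $\varprojlim Y_\alpha$ is induced from that of $\varprojlim\Delta_\alpha$. Since $\varprojlim Y_\alpha$ is a $T_0$-space, the map is injective, and it is a homeomorphism.
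\end{proof}

We denote this limit by $\mathfrak X$. It is the Riemann--Zariski space of $X$. For each frame, define a sheaf on $\Delta_\alpha$ by
\[
\sE_\alpha=\operatorname{Image}\big(\phi_\alpha^*:\rho_{T_\alpha*}\sK_p\to\rho_{Y_\alpha*}\sK_p\big).
\]
By (K2), its stalk at $\sigma$ is the subgroup of $K^M_p(K)$ generated by the symbols whose entries lie in $k^\times$ or are of the form $f^m$ with $m\in M_\sigma$. These sheaves are compatible with the maps $\Delta_\beta\to\Delta_\alpha$.

\begin{prop}\label{prop:limit}
For all $q$, the natural map
\[
\varinjlim_\alpha H^q(\Delta_\alpha,\sE_\alpha)\longrightarrow\varinjlim_\alpha H^q(Y_\alpha,\sK_p)
\]
is an isomorphism.
\end{prop}
\begin{proof}
We use the continuity of sheaf cohomology \cite[Tag 0A37]{St}. It says that for a directed inverse system of spectral spaces $V_\alpha$ with quasi-compact transition maps, and a compatible system of abelian sheaves $\sF_\alpha$, one has
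\[
\varinjlim H^q(V_\alpha,\sF_\alpha)=H^q\big(\varprojlim V_\alpha,\ \varinjlim\mathrm{pr}_\alpha^{-1}\sF_\alpha\big).
\]
This applies to both systems. By Lemma~\ref{lem:homeo}, the map in question is induced by a morphism of sheaves on $\mathfrak X$, and it is enough to check that this morphism is bijective on stalks.

Let $(y_\alpha)$ be a point of $\mathfrak X$, and let $\sigma_\alpha\in\Delta_\alpha$ be the image of $y_\alpha$. By (K1), the map of stalks is the inclusion
\[
\bigcup_\alpha(\sE_\alpha)_{\sigma_\alpha}\ \subset\ \bigcup_\alpha(\sK_p)_{y_\alpha}
\]
of subgroups of $K^M_p(K)$. The right side is generated by symbols $\{u_1,\dots,u_p\}$ whose entries are units at some $y_\alpha$. Choose $\beta\ge\alpha$ such that $S_\beta$ contains the $u_j$. They are units at $y_\beta$, so they have order zero along every boundary component through $y_\beta$. Hence the symbol lies in $(\sE_\beta)_{\sigma_\beta}$.
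\end{proof}

\subsection{Proof of the toric moving lemma}

\begin{proof}[Proof of Theorem~\ref{thm:ML}]
Fix a frame $\alpha$, which we drop from the notation. Let $\overline{\sG}{}^\bullet$ be the image of $\phi^*:\sG^\bullet_T\to\sG^\bullet_Y$. The map $\phi^*$ respects the decomposition by strata. So $\overline{\sG}{}^\bullet$ is a complex of flasque sheaves, and $\sG^\bullet_T(\Delta)\to\overline{\sG}{}^\bullet(\Delta)$ is surjective. The morphisms of complexes
\[
\rho_{T*}\sK_p\to\sE\to\overline{\sG}{}^\bullet\to\rho_{Y*}\sC^\bullet_Y
\]
and Proposition~\ref{prop:resol} give a factorization of $\phi^*$ as
\[
H^q(T,\sK_p)\xrightarrow{\ a\ }H^q(\Delta,\sE)\xrightarrow{\ b\ }H^q(\overline{\sG}{}^\bullet(\Delta))\xrightarrow{\ c\ }H^q(Y,\sK_p).
\]
The maps $a$ and $cb$ are compatible with change of frame, and the limit of $cb$ is the isomorphism of Proposition~\ref{prop:limit}. We shall not need any such compatibility for $b$ or $c$ alone.

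\medskip
\noindent{\bf Claim:} \emph{The map $ba$ is bijective for $q=p$ and surjective for $q=p-1$.}

By Proposition~\ref{prop:resol}, $ba$ is the map on cohomology induced by the surjection $\sG^\bullet_T(\Delta)\to\overline{\sG}{}^\bullet(\Delta)$. Both complexes vanish above degree $p$. The strata of $T$ and of $Y$ are non-empty and irreducible. So in degree $p$, the map $\sG^p_T(\Delta)\to\sG^p_Y(\Delta)$ is the identity of $\bigoplus_{|\sigma|=p}\Z$. The kernel of our surjection is therefore concentrated in degrees $\le p-1$, and the long exact sequence proves the Claim.
\medskip

By the Claim, $a$ is injective for $q=p$. Its limit is then injective too. Since the limit of $cb$ is bijective, $\phi^*$ is injective in the limit for $q=p$.

Now let $q$ be $p$ or $p-1$. By Proposition~\ref{prop:limit}, a class in the target is represented by $cb(\xi)$ for some frame and some $\xi\in H^q(\Delta,\sE)$. By the Claim, there is $\eta\in H^q(T,\sK_p)$ with $ba(\eta)=b(\xi)$. Then $\phi^*(\eta)=cb(\xi)$. This proves the surjectivity and completes the proof.
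\end{proof}

\section{Application to Chow rings and algebraic cobordism}\label{sec:appl}

We can now prove our main result.

\begin{thm}\label{thm:main}
Let $X$ be a variety over a field of characteristic zero. Then the maps
\[
A^*(X)\to\bCH^*(X)\qquad\text{and}\qquad A^*_\Omega(X)\to\bOm^*(X)
\]
of \eqref{eqn:theta} are isomorphisms of graded rings.
\end{thm}

We first extend the moving lemma to cobordism.

\begin{prop}\label{prop:cob}
The maps $\varinjlim\CH^*(T_\alpha)\to\bCH^*(X)$ and $\varinjlim\Omega^*(T_\alpha)\to\bOm^*(X)$ are isomorphisms.
\end{prop}
\begin{proof}
The first assertion follows from Theorem~\ref{thm:ML}, (K3) and Lemma~\ref{lem:exist}. For the second, fix $p$ and consider the maps of spectra
\[
\varinjlim_\alpha\ \Phi_j(T_\alpha)/\Phi_l(T_\alpha)\longrightarrow\varinjlim_\alpha\ \Phi_j(Y_\alpha)/\Phi_l(Y_\alpha),\qquad 0\le j<l .
\]
Let $C_{j,l}$ be the cofiber. Suppose first that $l=j+1$. By \eqref{eqn:layers} and (K3), both sides have no negative homotopy groups, and Theorem~\ref{thm:ML} shows that the map is bijective on $\pi_0$ and surjective on $\pi_1$. (Both sides are zero if $p+j<0$.) Thus $\pi_iC_{j,j+1}=0$ for $i\le1$. This property is stable under extensions, so it holds for every $C_{0,l}$. In particular, the map above with $j=0$ is bijective on $\pi_0$.

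Now take $l>0$ with $p+l>n$. The hypothesis of (S2) holds for all $Y_\alpha$, and for all $T_\alpha$ by Proposition~\ref{prop:resol}. For each of these schemes $V$, (S1) and (S2) give $\pi_0(\Phi_0(V)/\Phi_l(V))=\Omega^p(V)$. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We treat the two cases together. Let $h^*$ be $\CH^*$ or $\Omega^*$, and let $A$ be the corresponding ring of Definition~\ref{defn:rings}. Let $\alpha=(Y,D,S)$ be a frame. If $\{i,j\}\notin\Delta$, then $(\sO(D_i),\sO(D_j))$ is a disjoint pair. For $s\in S$, the divisor $\sum_i\ord_{D_i}(s)D_i$ is principal. So Proposition~\ref{prop:SR}, with $N\ge n$, gives a homomorphism
\[
\lambda_\alpha:h^*(T_\alpha)\to A,\qquad x_i\mapsto x_{\sO(D_i)} .
\]

These maps are compatible with change of frame. Indeed, let $\beta\ge\alpha$, write $D'_j$ and $B'_j$ for the boundary components of $Y_\beta$ and $T_\beta$, and suppose that $D_i$ pulls back to $\sum_ja_{ij}D'_j$. Let $\sigma\in\Delta_\beta$, and choose $m\in M_\alpha$ such that $f^m$ is an equation of $D_i$ on $(Y_\alpha)_{\bar\sigma}$. Then $t^m$ is an equation of $B_i$ on $(T_\alpha)_{\bar\sigma}$. For $j\in\sigma$, its pull-back has order $\ord_{D'_j}(f^m)=a_{ij}$ along $B'_j$. Hence $B_i$ pulls back to $\sum_ja_{ij}B'_j$, and this gives the compatibility on the generators $x_i$.

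We thus get homomorphisms
\[
\varinjlim_\alpha h^*(T_\alpha)\xrightarrow{\ \lambda\ }A\longrightarrow\varinjlim_\alpha h^*(Y_\alpha).
\]
Since $\phi^*B_i=D_i$, the composite is $\phi^*$, which is bijective by Proposition~\ref{prop:cob}. By Lemma~\ref{lem:exist}, every element of $\bPic(X)$ is represented by a combination of the boundary components of some frame. So $\lambda$ is surjective. It follows that both maps are bijective.
\end{proof}

\subsection{Presentation in terms of the function field}
For $k$-subspaces $V,W\subset K$, let $VW$ be the span of the products $vw$. The description of $\bPic(X)$ in the next proof is due to Kaveh and Khovanskii \cite{KK}; we include the short argument.

\begin{cor}\label{cor:field}
Let $X$ be a projective variety of dimension $n$ over $k$, with function field $K$. Then $\bCH^*(X)$ is the commutative graded ring with one generator $\{V\}$ of degree one for each non-zero finite-dimensional $k$-subspace $V\subset K$, and with the relations
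\begin{enumerate}
\item $\{VW\}=\{V\}+\{W\}$,
\item $\{V\}=0$ if $\dim V=1$,
\item $\big(\{V+W\}-\{V\}\big)\big(\{V+W\}-\{W\}\big)=0$.
\end{enumerate}
If $X$ is smooth, the part of degree $n$ of this ring is $\CH_0(X)$.
\end{cor}
\begin{proof}
Let $P$ be the abelian group defined by (1) and (2). The fractional ideal $V\sO\subset K$ is invertible on a sufficiently high model, and this gives a homomorphism $P\to\bPic(X)$. It is surjective, because on a projective model every line bundle is a difference of two globally generated ones.

Every element of $P$ has the form $\{V\}-\{W\}$. Suppose that such an element maps to zero. After multiplying $W$ by an element of $K^\times$, we may assume that $V\sO$ and $W\sO$ are the same invertible subsheaf $L\subset K$ on a model $Y$. Let $H\subset K$ be an ample invertible subsheaf on $Y$, and put $U=H^0(Y,H^r)$. For $r$ large, Serre's vanishing theorem gives $VU=H^0(Y,L\otimes H^r)=WU$. So $\{V\}=\{W\}$, and $P=\bPic(X)$.

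On a model where $V\sO$, $W\sO$ and $(V+W)\sO$ are invertible, the inclusions of the first two into the third vanish along disjoint divisors. So the factors in (3) form a disjoint pair. Conversely, let $D$ and $D'$ be disjoint effective Cartier divisors on a model $Y$. Choose a Cartier divisor $G$ such that $\sO(G+D)$ and $\sO(G+D')$ are globally generated, and let $V,W\subset K$ be their spaces of sections. Then $(V+W)\sO=\sO(G+D+D')$, and the factors in (3) are $\sO(D')$ and $\sO(D)$. Hence the ring in the statement is $A^*(X)$, and Theorem~\ref{thm:main} applies.

The last assertion follows from the birational invariance of $\CH_0$ for smooth projective varieties ({\sl cf.} \cite[Example 16.1.11]{Fu}).
\end{proof}

Thus the intersection product of $n$ linear systems, with values in $\CH_0(X)$, is universal among the symmetric multi-additive functions of $n$ subspaces of $K$ which respect (2) and (3).

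\subsection{Detection by singular cohomology}
The schemes $T_\alpha$ and the maps between them are defined by monomials. So they make sense over $\C$, whatever the field $k$ is.

\begin{cor}\label{cor:top}
There is an injective ring homomorphism
\[
\bCH^*(X)\longrightarrow\varinjlim_\alpha H^{2*}(T_\alpha(\C),\Z).
\]
If $X$ is smooth, it embeds $\CH^*(X)$ in the ring on the right.
\end{cor}
\begin{proof}
The relations of Proposition~\ref{prop:SR} hold for the topological Chern classes of the $\sO(B_i)$. We get compatible maps $\CH^*(T_\alpha)\to H^{2*}(T_\alpha(\C),\Z)$, and by Proposition~\ref{prop:cob} it suffices to show that they are injective. Let $T'$ be the smooth toric variety in the proof of Proposition~\ref{prop:SR}, formed over $\C$ with $N$ large. Then $\CH^*(T_\alpha)=\CH^*(T')$. The composite of our map with the pull-back to $T'(\C)$ is the cycle class map of $T'$. By a theorem of Franz \cite{Fr}, the integral cycle class map of a smooth complex toric variety, complete or not, is injective.
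\end{proof}

\section{Remarks and examples}\label{sec:rem}

\subsection{The range of the moving lemma}

\begin{exm}
Surjectivity in Theorem~\ref{thm:ML} fails for $q=p-2$. Let $X$ be an elliptic curve over $\C$, so that $X$ is its own only model, and take $p=2$ and $q=0$. By (K2), a class on the open torus of $T_\alpha$ with no residues is a sum of symbols in constants and in monomials $t^m$ with $\ord_i(m)=0$ for all $i$. For such $m$, the function $f^m$ is constant. So the image of $\phi^*$ is the image of $K_2(\C)$ in $H^0(X,\sK_2)$. The real regulator vanishes on this subgroup. If $X$ has complex multiplication, it does not vanish on $H^0(X,\sK_2)$, by Bloch \cite{Bl}.
\end{exm}

\subsection{Positive and mixed characteristic}
Our proof of Theorem~\ref{thm:ML} depends on resolution of singularities through Lemma~\ref{lem:exist}. Without it, Theorem~\ref{thm:K} still identifies the ring $A^*(X)$ after tensoring with $\Q$.

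\begin{cor}\label{cor:Q}
Let $X$ be an integral Noetherian scheme of finite dimension $n$ with an ample line bundle. Then $A^p(X)_\Q=0$ for $p>n$, and $[L]\mapsto\exp(x_L)$ defines a ring isomorphism $\bK_0(X)_\Q\cong A^*(X)_\Q$.
\end{cor}
\begin{proof}
On every model, a product of $n+1$ classes of rank zero vanishes in $K_0$ \cite[Chapter V, \S3]{FL}. So $x_L\mapsto\log[L]$ is defined. It respects the relations, because $\log[L]$ is a multiple of $1-[L]$. We get a homomorphism $\ell:A^*(X)_\Q\to\bK_0(X)_\Q$ which is zero in degrees $>n$.

By Theorem~\ref{thm:K}, $[L]\mapsto\exp(x_L)$ defines a homomorphism from $\bK_0(X)_\Q$ to $A^*(X)_\Q/A^{>N}(X)_\Q$ for every $N$. Its composite with $\ell$ is the quotient map. Hence $A^{>n}(X)_\Q=0$, and the two maps are inverse to each other, as one checks on generators.
\end{proof}

In particular, the rational Chow ring of a smooth quasi-projective variety over any field embeds in $A^*(X)_\Q$. Indeed, it is isomorphic to $K_0(X)_\Q$ by Riemann--Roch. For a model $\pi:Y\to X$, the map $\pi_*\pi^*$ on $K_0(X)$ is multiplication by a class of rank one, which is a unit. We leave the integral statement open.

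\begin{ques}
Let $X$ be an integral quasi-projective scheme over a field of positive characteristic. Is the natural map $A^p(X)\to\varinjlim_Y H^p(Y,\sK_p)$ bijective, where $Y$ runs over all models?
\end{ques}

\end{document}
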